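# Three-manifold groups are linear in a dimension bounded by their rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 3-manifold group generated by $d$ elements embeds in $GL_n(\mathbb C)$, with $n$ depending only on $d$. A single $n$ works for all graph manifolds. A single $n$ also works for all 3-manifolds after passing to finite covers. The main tool is a deformation theorem for the symmetric powers of a hyperbolic holonomy, with estimates uniform in both the manifold and the power.

## 1. Introduction

All 3-manifold groups below are finitely generated. We use geometrization and the other standard facts in [AFW] freely.

### Known results

Thurston asked whether every 3-manifold group embeds in $GL_4(\mathbb R)$, and Button [Bu] showed that the answer is no. Linearity in some dimension is classical for geometric manifolds. It was proved for mixed manifolds by Przytycki–Wise [PW] and for nonpositively curved graph manifolds by Liu [Li]. Wise [Wi] and Wu–Ye [WY] settled the remaining graph manifolds in 2026. Wise embeds a finite-index subgroup of each such group in $GL_5(\mathbb R)$.

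In the non-geometric cases these proofs pass to a finite cover, so they give no bound on the dimension. The degree of the cover cannot be bounded in terms of the rank. For example, the splice of two $(p,q)$-torus knots, with $p<q$ prime, has rank at most four and no proper cover of degree less than $p$.

Whether there is a uniform bound is Problem 3.37(b) of [K3]. Groves, Hull and Liang [GHL] wanted such a bound in order to apply the Hilbert basis theorem, and described it as out of reach of current methods. They proved its main consequence, that the family of 3-manifold groups is equationally noetherian, using $\mathbb R$-trees instead.

### New results

**Theorem A.** For every $d$ there is $n(d)$ such that every 3-manifold group generated by $d$ elements embeds in $GL_{n(d)}(\mathbb C)$.

The dimension depends on much less than the rank. Let $M$ be compact, orientable and irreducible, with empty or toroidal boundary. For each hyperbolic JSJ piece, count the boundary tori that are glued to hyperbolic pieces or to twisted $I$-bundles over the Klein bottle. Let $b(M)$ be the largest count, or $0$ if there are no hyperbolic pieces.

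**Theorem B.** The group $\pi_1M$ embeds in $GL_n(\mathbb C)$ with $n$ depending only on $b(M)$. In particular, one $GL_n(\mathbb C)$ contains all graph manifold groups.

**Theorem C.** There is an absolute constant $n$ such that every 3-manifold group has a finite-index subgroup that embeds in $GL_n(\mathbb C)$.

**Corollary D.**

1. Every $d$-generated limit group over the family of 3-manifold groups embeds in $GL_{n(d)}(\mathbb C)$.
2. Every finitely generated group that is residually a 3-manifold group is linear over $\mathbb C$.
3. (Groves–Hull–Liang.) The family of 3-manifold groups is equationally noetherian.

I do not remove the dependence on $b(M)$, so Problem 3.37(b) remains open in its strongest form. By Theorem B, a negative answer would require hyperbolic pieces with unboundedly many cusps.

### Method

The complete holonomies of two hyperbolic pieces generally disagree on a common torus. We deform their $k$-dimensional symmetric powers until the *logarithms* of the peripheral eigenvalues differ by $k$ distinct points of $2\pi\sqrt{-1}\,H^1(T;\mathbb Z)$. The eigenvalues then agree. This requires logarithms of size $\sqrt k$, and Section 2 shows that such a deformation is small when $k$ is large.

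The deformations were constructed locally, for a fixed manifold and fixed $k$, by Menal-Ferrer–Porti [MP]. Bounds uniform in the manifold for $SL_2$ are due to Hodgson–Kerckhoff [HK].

Section 3 uses infinitesimal deformations of the matched representations to insert faithful summands. Section 4 extends the result over the Seifert pieces, and Section 5 bends it to a faithful representation. Section 6 proves Theorem C.

## 2. A uniform deformation theorem

### 2.1. Statement

Fix an odd integer $r\ge100$, large enough for its two uses in §2.4 and §3.1. Call a complete oriented finite-volume hyperbolic 3-orbifold $O$ *admissible* if its cusps are tori and its singular locus consists of disjoint simple closed geodesics with cone angle $2\pi/r$. Let $O^\circ$ be the complement of the singular locus.

If a cusp $c$ has cross-section $T_c=\mathbb C/\Lambda$ of area $A$, with coordinate $z$ as in §2.4, put
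$$\alpha_c=[dz]/\sqrt A\in H^1(T_c;\mathbb C).$$
Let $k$ be odd, index the coordinates of $\mathbb C^k$ by $|i|\le (k-1)/2$, and put
$$\Omega_B=\Big\{u\in\mathbb C^k:\ \sum u_i=0,\ \ |u_i|<B\sqrt k,\ \ \Big|\sum u_i^3\Big|<Bk^2\Big\}.$$

**Theorem 2.1.** Given $B,b\ge1$, there are $C$ and $k_0$ such that the following holds for all odd $k\ge k_0$ and all admissible $O$ with at most $b$ cusps.

There is a holomorphic family $\eta(u,\zeta):\pi_1O^\circ\to SL_k(\mathbb C)$. Its parameters are a vector $u_c\in\Omega_B$ for each cusp $c$, and a sufficiently small vector $\zeta_s\in\mathbb C^k$ of sum zero for each singular geodesic $s$. Up to conjugations holomorphic in the parameters, its peripheral restrictions are as follows.

(a) On $T_c$ it is $\gamma\mapsto\exp(\alpha_c(\gamma)X_c+\bar\alpha_c(\gamma)Y_c)$, where $X_c,Y_c$ are holomorphic, traceless and commute. The eigenvalues of $X_c$ are the $u_{c,i}$. The corresponding eigenvalues $y_{c,i}$ of $Y_c$ are holomorphic and satisfy
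$$|y_{c,i}|\le Ck^{-1/2}.$$
Permuting the $u_{c,i}$ permutes the $y_{c,i}$ in the same way.

(b) On the torus around $s$ it is diagonal, with characters $\chi_{s,i}$ that take the values $\exp(2\pi\sqrt{-1}\,i/r+\zeta_{s,i})$ on the meridian. When $\zeta=0$, the characters $|\chi_{s,i}|$ are not all equal.

In the rest of this section $k$ is large, and constants depend on $B$ and $b$ but never on $k$ or $O$. Only the allowed size of $\zeta$ depends on $k$ and $O$.

### 2.2. Linear algebra

Let $\mathfrak g=\mathfrak{sl}_k(\mathbb C)$, with the Hilbert–Schmidt norm $|\cdot|$. Let $E$ be the matrix with superdiagonal entries $\sqrt{p(k-p)}$, $1\le p<k$, and put $F=E^*$, $H=[E,F]$. This triple defines the embedding $\mathrm{Sym}^{k-1}:PSL_2(\mathbb C)\to SL_k(\mathbb C)$. It gives an orthogonal decomposition into irreducibles
$$\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_{k-1},\qquad \dim\mathfrak g_j=2j+1,\qquad \mathfrak g_1=\langle E,H,F\rangle .$$

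Let $N$ act as $j$ on $\mathfrak g_j$. Let $|\cdot|_*$ be the Hermitian norm obtained from $|\cdot|$ by dividing by $k$ on $\mathfrak g_1$ and leaving the other summands unchanged. For $x\in\mathfrak g_1$ and $a,a'\in\mathfrak g$,
$$|[x,a]|_*\le Ck^{-1/2}|x|_*|Na|_*,\qquad |N[a,a']|\le C(|Na||a'|+|a||Na'|).\tag{1}$$
The first bound holds because $|E|_*\asymp k^{1/2}$. The second is the Leibniz rule, since the Casimir formula gives $|Na|\asymp|[E,a]|+|[H,a]|+|[F,a]|$.

Let $\pi$ be the orthogonal projection onto $\ker\operatorname{ad}E$. Let $R$ be the pseudo-inverse of $\operatorname{ad}E$, so that $R\operatorname{ad}E=1-\pi$ and $\pi R=0$. In an orthonormal weight basis of $\mathfrak g_j$ we have $[E,v_m]=\sqrt{(j-m)(j+m+1)}\,v_{m+1}$. Hence
$$|Ra|\le|N^{-1/2}a|,\qquad |R[F,a]|\le\sqrt2\,|a|.\tag{2}$$

Suppose $\xi$ is strictly lower triangular and $\|R\operatorname{ad}\xi\|\le\frac12$. Put $X=E+\xi$ and $\Theta_\xi=(1+R\operatorname{ad}\xi)^{-1}$. Then $\pi\Theta_\xi=\pi$ and
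$$\Theta_\xi R\operatorname{ad}X=1-\Theta_\xi\pi.\tag{3}$$
The matrix $X$ is cyclic, so its centralizer in $\mathfrak g$ is abelian of dimension $k-1$. By (3) and a dimension count, $\Theta_\xi\pi$ is the projection onto this centralizer along $\ker\pi$. In particular $\Theta_\xi E=X$.

### 2.3. Prescribing eigenvalues

**Lemma 2.2.** There is a strictly lower triangular matrix
$$\xi(u)=\sum_{j=1}^{47}t_jF^j+\xi^\sharp$$
such that $E+\xi(u)$ has eigenvalues $u_i$. Its entries on the $j$th subdiagonal are symmetric homogeneous polynomials of degree $j+1$ in $u$. For $u\in\Omega_B$,
$$|t_1|\le C/k,\qquad |t_jF^j|\le Ck^{-1/2}\ \ (j\ge2),\qquad |\xi^\sharp|\le Ck^{-10}.$$

*Proof.* Choose the $t_j$ successively so that $X_1=E+\sum t_jF^j$ satisfies $\operatorname{tr}X_1^m=\sum u_i^m$ for $2\le m\le48$. In this equation $t_{m-1}$ has coefficient $m|F^{m-1}|^2\asymp k^{2m-1}$. Each other term on the left is a monomial $t_{j_1}\cdots t_{j_q}$ with $q\ge2$ and $\sum(j_a+1)=m$, and its coefficient is $O(k^{1+2\sum j_a})$.

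By induction $t_j=O(k^{(j+1)/2-2j})$, so $|t_jF^j|=O(k^{1-j/2})$. This gives the stated bounds for $j\neq2$. For $j=2$ use the equation $3t_2|F^2|^2=\sum u_i^3$.

For a matrix $E+\xi$ and an interval $I=[p,q]$ with $p<q$, define the weight $w(I)=\xi_{qp}E_{p,p+1}\cdots E_{q-1,q}$. Expanding the determinant gives
$$\det(x-E-\xi)=\sum_{\mathcal I}x^{\,k-\sum_{I\in\mathcal I}|I|}\prod_{I\in\mathcal I}(-w(I)),\tag{4}$$
where $\mathcal I$ runs over families of disjoint intervals. For $X_1$ we have $w(I)=O(k^{|I|/2})$, and $w(I)=0$ if $|I|>48$.

Let $I_1\subset\dots\subset I_k$ be intervals with $|I_m|=m$, growing alternately left and right from the middle index. Let $B_m(x)$ be the principal minor of $x-X_1$ on the complement of $I_m$, and let $B_0=\det(x-X_1)$. Thus $B_m$ is monic of degree $k-m$. Write
$$B_0-\prod_i(x-u_i)=\sum_m a_mB_m ,$$
and note that $a_0=a_1=0$. Let $\xi^\sharp$ add $a_m$ to the weight of $I_m$ for each $m\ge2$. Any two of the $I_m$ meet, so by (4) the matrix $X_1+\xi^\sharp$ has eigenvalues $u_i$. Symmetry and homogeneity are clear.

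It remains to bound the $a_m$. The minors of $x-X_1$ on initial intervals satisfy
$$\delta_n=x\delta_{n-1}-\sum_{l\ge2} w([n-l+1,n])\,\delta_{n-l}.$$
By induction, $\delta_n/\delta_{n-1}=x(1+O(k/|x|^2))$ for $|x|\ge C\sqrt k$. The same holds for terminal intervals. Expanding at the middle index gives the same estimate for $B_0/B_1$. So all zeros of all the $B_m$ are $O(\sqrt k)$, and $|B_m/B_{m+1}|\le2|x|$ on the circle $|x|=k^{3/4}$.

Put $h_m=\sum_{l\ge m}a_lB_l/B_m$. The first 48 power sums agree, so taking logarithms gives
$$h_0=1-\prod_i(x-u_i)/B_0=O(k^{-11})$$
on that circle. Moreover $a_m=h_m(\infty)$ and $h_{m+1}=(h_m-a_m)B_m/B_{m+1}$. By the maximum principle,
$$|a_m|\le Ck^{-11}(4k^{3/4})^m .$$

The entries of $E$ inside $I_m$ are its $m-1$ largest. The product of all $k-1$ superdiagonal entries is $(k-1)!$, so the product of these is at least $(k/3)^{m-1}$. The corresponding entry of $\xi^\sharp$ is therefore at most $Ck^{-10}(12k^{-1/4})^m$. ∎

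For $\xi=\xi(u)$ with $u\in\Omega_B$, and $s=0,1,2$, it follows that
$$|N^2\xi|_*\le Ck^{-1/2},\qquad |N^s(\Theta_\xi-1)a|_*\le Ck^{-1/2}|N^{s-1/2}a|_*,\qquad|\Theta_\xi a|\le2|a|.\tag{5}$$
The first bound is immediate. By the Neumann series, the others follow once the middle bound is known for $R\operatorname{ad}\xi$ in both norms. We check this term by term.

- For $t_1F$, use the second bound in (2) and $N\le k$.
- For $2\le j\le47$, the operator $\operatorname{ad}(t_jF^j)$ shifts the index of a summand by at most 47. Its norm is $O(k^{-1/2})$ in both norms, using (1) for inputs in $\mathfrak g_1$. Now apply the first bound in (2).
- The bound on $\xi^\sharp$ absorbs all the powers of $k$ involved.

### 2.4. The linear problem

Write $O=\Gamma\backslash\mathbb H^3$ and $\mathbb H^3=PSL_2(\mathbb C)/SO(3)$, with base point $o$. Elementary subgroups of $\Gamma$ are abelian, so the Margulis thin part consists of disjoint cusps and tubes. Call a component *deep* if it is a cusp or a tube whose radius exceeds a fixed large constant. For $r$ large, all singular tubes are deep.

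After conjugation, the stabilizer of a deep component is $\{\exp(zK):z\in\Lambda\}$, where $\Lambda\subset\mathbb C$ is a lattice and
$$K=E+\epsilon F,\qquad|\epsilon|\le10^{-3}.$$
Here $\epsilon=0$ for a cusp. For a tube, $\Lambda$ contains the meridian. The outermost layer of the component, its *collar*, has coordinates
$$(z,\rho)\in\mathbb C/\Lambda\times[-1,1]\longmapsto\exp(zK)\exp(\rho H/2)\,o,$$
with $\rho$ increasing into the thin part. The *inner collar* is $0\le\rho\le1$.

Let $O_1$ be $O$ with everything beyond $\rho=1$ removed from each deep component. It has uniformly bounded local geometry, because tubes of bounded radius have cores of length bounded below. In particular, the areas $A$ of the tori $\mathbb C/\Lambda$ are bounded below.

The bundle $\Gamma\backslash PSL_2(\mathbb C)\times_{SO(3)}\mathfrak g$ has a unitary connection $\nabla$ and a flat connection $D$. Both preserve the summands $\mathfrak g_j$. Write $a_\rho=\operatorname{Ad}(\exp(-\rho H/2))a$. On a collar, in the unitary frame $\exp(zK)\exp(\rho H/2)$,
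$$D=d+\operatorname{ad}\big(K_\rho\,dz+\tfrac12H\,d\rho\big),\qquad K_\rho=e^{-\rho}(E+\epsilon e^{2\rho}F).$$
The metric there is $|e^{-\rho}dz+\bar\epsilon e^\rho d\bar z|^2+d\rho^2$.

Let $\mathfrak z=\ker\operatorname{ad}K$. The spaces $\mathfrak z_\rho$ form a trivial flat subbundle of abelian Lie algebras. Put $\vartheta=d\bar z+\kappa\,dz$, where $\kappa=0$ for a cusp and $\kappa=\epsilon/|\epsilon|$ for a tube. In a tube, $\vartheta$ has period zero on the meridian.

Using $|\cdot|_*$ on the fibers, define norms on bundle-valued forms by
$$\|\omega\|_s^2=\sum_{p=0}^s\|N^{s-p}\nabla^p\omega\|_{L^2}^2,\qquad\|\omega\|_{\mathcal X}=\|N^{-1/2}\omega\|_2 .$$
Thus $\|\omega\|_1\le\|\omega\|_{\mathcal X}$ and $\|\omega\|_2\le k^{1/2}\|\omega\|_{\mathcal X}$. In local frames the connection coefficients and their derivatives are $O(j)$ on $\mathfrak g_j$. So replacing $\nabla$ by partial derivatives gives uniformly equivalent norms.

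Higher-order reflection in $\rho$, followed by a cutoff, extends sections and forms from an inner collar to $O_1$, with support in that collar. Denote this operator by $\mathcal E$. It is uniformly bounded for $\|\cdot\|_s$, $s\le3$.

**Lemma 2.3.** On $O_1$ we have $\|[\omega\wedge\omega']\|_1\le Ck^{1/4}\|\omega\|_{\mathcal X}\|\omega'\|_{\mathcal X}$.

*Proof.* If $\omega$ takes values in $\mathfrak g_1$, then (1) and the embeddings $H^2\subset L^\infty$, $H^1\subset L^4$ give the bound
$$Ck^{-1/2}\|\omega\|_2\|\omega'\|_2\le C\|\omega\|_{\mathcal X}\|\omega'\|_{\mathcal X}.$$
If neither form has a $\mathfrak g_1$-component, (1) gives $C(\|\omega\|_1\|\omega'\|_\infty+\|\omega\|_\infty\|\omega'\|_1)$. Agmon's inequality in dimension three gives
$$\|\omega\|_\infty\le C\|\omega\|_1^{1/2}\|\omega\|_2^{1/2}\le Ck^{1/4}\|\omega\|_{\mathcal X}.$$
These Sobolev inequalities hold for Hilbert-space-valued functions with constants independent of the dimension. ∎

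Let $\mathcal Z$ be the space of closed 2-forms on $O_1$ that vanish on all inner collars, with norm $\|\cdot\|_1$.

Let $\mathcal X$ be the space of 1-forms on $O_1$, with norm $\|\cdot\|_{\mathcal X}$, that satisfy the following condition on each inner collar. The form is closed, takes values in $\mathfrak z_\rho$, and as a $\mathfrak z$-valued form has class $Z\otimes[\vartheta]$ for some $Z\in\mathfrak z$.

**Lemma 2.4.** There is a linear map $G:\mathcal Z\to\mathcal X$ with $DG=1$ and $\|G\|\le C$.

*Proof.* We may work in a single $\mathfrak g_j$. Extend $\beta\in\mathcal Z$ by zero to $O$.

*Step 1: solving on $O$.* By the Matsushima–Murakami formula [MM], the Hodge Laplacian $\Delta$ of $D$ is that of $\nabla$ plus an algebraic operator. This operator is $j(j+1)$ in degrees 0 and 3. In degree 1 it is
$$(\omega_p)\mapsto\Big(j(j+1)\omega_p+\sum_q[S_p,S_q]\omega_q\Big),$$
where $S_1,S_2,S_3$ are the spin-$j$ matrices. By Clebsch–Gordan its eigenvalues are $j^2$, $j^2+j+1$ and $(j+1)^2$. The Hodge star gives the same eigenvalues in degree 2. Hence $\Delta\ge j^2$.

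The form $\omega=D^*\Delta^{-1}\beta$ satisfies $D\omega=\beta$ and $\Delta\omega=D^*\beta$. The operator $\Delta-\nabla^*\nabla$ has order zero and norm $O(j^2)$. So $j^2\|\omega\|_{L^2}$ and $\|\nabla^*\nabla\omega\|_{L^2}$ are at most $C\|\beta\|_1$. The curvature of $\nabla$ is parallel and $O(j)$, so integration by parts gives
$$\|\omega\|_2\le C\|\beta\|_1 .$$

*Step 2: the class of $\omega$ on a collar.* The form $\omega$ is closed beyond $\rho=0$ in each deep component. We claim that on the inner collar
$$\omega=D\phi_0+Z_\rho\vartheta\tag{6}$$
for some section $\phi_0$ and some $Z\in\mathfrak z$.

For a tube, the holonomy is diagonalizable with invariants $\mathfrak z$. So the first cohomology of the solid tube is $\mathfrak z\otimes[\vartheta]$, which gives (6).

For a cusp, every class has a representative $a_\rho dz+Z_\rho d\bar z$ with $a$ of lowest weight. The lowest-weight component of the mean of $\omega_z$ at height $\rho$ is then $e^{j\rho}a$. Since $\omega\in L^2(O)$, we must have $a=0$.

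*Step 3: a change of gauge.* Let $\Pi_\rho$ be the projection onto $\ker\pi$ along $\mathfrak z_\rho$. By (2) and (3), $\Pi_\rho=R_\rho\operatorname{ad}K_\rho$ for an operator $R_\rho$, with $\|\Pi_\rho\|\le C$ and $\|R_\rho\|\le Cj^{-1/2}$. Their $\rho$-derivatives satisfy the same bounds. Also $\Pi_\rho$ commutes with $\partial_\rho+\frac12\operatorname{ad}H$, which preserves its kernel and image.

Let $\mathcal B$ be the Fourier multiplier on $\mathbb C/\Lambda$ with $\mathcal B\partial_{\bar z}=\partial_z$ and $\mathcal B1=\kappa$. Its symbol has modulus at most one, whatever the shape of the torus. By (6), $[K_\rho,\phi_0]=\omega_z-\mathcal B\omega_{\bar z}$. Therefore $\phi=\Pi_\rho\phi_0$ satisfies
$$\phi=R_\rho(\omega_z-\mathcal B\omega_{\bar z}),\qquad\partial_{\bar z}\phi=\Pi_\rho\omega_{\bar z},$$
$$\partial_z\phi=\mathcal B\Pi_\rho\omega_{\bar z},\qquad\partial_\rho\phi=\Pi_\rho\,\omega(\partial_\rho)-\tfrac12[H,\phi].$$
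These formulas give $\|\phi\|_3\le Cj^{1/2}\|\omega\|_2$, with both norms taken on the inner collar.

Put $G\beta=\omega-\sum D\mathcal E\phi$, summed over the collars. Since $\phi_0-\phi$ takes values in $\mathfrak z_\rho$, we have $G\beta\in\mathcal X$. The collars are disjoint, so $\|G\beta\|_2\le Cj^{1/2}\|\beta\|_1$. ∎

### 2.5. Proof of Theorem 2.1

At a cusp of area $A$, put $X=E+\xi(u_c/\sqrt A)$. By homogeneity,
$$X_\rho=e^{-\rho}\big(E+\xi(e^\rho u_c/\sqrt A)\big).$$
Let $\Theta_\rho$ be the operator $\Theta_\xi$ for $\xi=\xi(e^\rho u_c/\sqrt A)$. For a singular geodesic $s$, let $\mu_s\in\Lambda$ be its meridian, and regard $\zeta_s$ as the element of $\mathfrak z$ with eigenvalues $\zeta_{s,i}$. Define
$$\omega_0=\sum_c\mathcal E\big((X-E)_\rho\,dz\big)+\sum_s\mathcal E\big((\zeta_s)_\rho\,dz/\mu_s\big),\qquad L\omega=\sum_c\mathcal E\big((\Theta_\rho-1)\omega\big).$$

After enlarging $B$, the bounds (5) hold for $\xi(\lambda u_c)$ with $\lambda$ in any fixed disc. Cauchy's estimates then control $\rho$-derivatives. The Schwarz lemma gives an extra factor $|\lambda|$ in the first bound of (5), which cancels the factor $\sqrt A$ coming from integration over the collar. There are at most $b$ cusps, so for small $\zeta$,
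$$\|\omega_0\|_2\le Ck^{-1/2},\qquad\|L\omega\|_2\le Ck^{-1/2}\|\omega\|_{\mathcal X}.\tag{7}$$

For $\omega\in\mathcal X$ put $\varpi=\omega_0+\omega+L\omega$. The connection $D+\varpi$ is flat on every inner collar. Indeed, in the frame $\exp(zK)$ its connection form is
$$X\,dz+\Theta_0\omega\quad\text{at a cusp},\qquad (K+\zeta_s/\mu_s)\,dz+\omega\quad\text{in a tube},\tag{8}$$
with $\zeta_s=0$ for a nonsingular tube. Each of these forms is closed and takes values in a fixed abelian algebra.

The curvature of $D+\varpi$ is $\mathcal F=D\omega+Q(\omega)$, where
$$Q(\omega)=D\omega_0+DL\omega+\tfrac12[\varpi\wedge\varpi].$$
Let $P$ be the $\|\cdot\|_1$-orthogonal projection onto $\mathcal Z$. By (7) and Lemmas 2.3 and 2.4, the map $\omega\mapsto-GPQ(\omega)$ preserves a ball of radius $Ck^{-1/2}$ in $\mathcal X$, and has Lipschitz constant $O(k^{-1/4})$ there. Its fixed point $\omega$ is holomorphic in $(u,\zeta)$, is symmetric in each $u_c$, and vanishes at the origin.

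Kuranishi's argument now shows that $\mathcal F=0$. We have $\mathcal F=(1-P)Q$, so $P\mathcal F=0$. If $\mathcal F\not\equiv0$, take its lowest nonzero homogeneous Taylor term in $(u,\zeta)$. This term is closed by the Bianchi identity, and it vanishes on the inner collars. So it lies in $\mathcal Z$, and is both fixed and killed by $P$, a contradiction.

We have obtained flat connections of class $H^2\subset C^0$ on $O_1$, holomorphic in the parameters. By (8), the meridians of the nonsingular deep tubes have trivial holonomy. So the holonomy defines representations $\eta(u,\zeta)$ of $\pi_1O^\circ$.

On a collar, the coefficient $Z$ of the class of $\omega$ is the mean of $\omega_{\bar z}$ at $\rho=0$. The trace inequality gives $\sqrt A\,|Z|_*\le Ck^{-1/2}$. Write $Z=aK+Z'$ with $Z'\perp\mathfrak g_1$. Then
$$|a|\le C/k,\qquad\sqrt A\,|Z'|\le Ck^{-1/2}.$$

At a cusp, (8) gives the holonomy in (a), with
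$$X_c=\sqrt A\,X,\qquad Y_c=\sqrt A\,\Theta_0Z=aX_c+\sqrt A\,\Theta_0Z' .$$
The $u_{c,i}$-eigenspace of $X_c$ is a line, spanned by a vector with first coordinate 1 that is polynomial in $u_c$. The eigenvalue $y_{c,i}$ of $Y_c$ on this line is therefore holomorphic and permutation-equivariant. Finally,
$$|y_{c,i}|\le|a||u_{c,i}|+2\sqrt A\,|Z'|\le Ck^{-1/2}.$$

In a singular tube, $K$ has eigenvalues $2i\sqrt\epsilon$ for $|i|\le(k-1)/2$, and (8) gives the meridian values in (b). Suppose $\zeta=0$. Since $\operatorname{tr}(KZ')=0$,
$$\sum_i i\log|\chi_{s,i}(\gamma)|=2\operatorname{Re}\big(\sqrt\epsilon\,z(\gamma)+a\sqrt\epsilon\,\vartheta(\gamma)\big)\sum_i i^2 .$$
We have $|\sqrt\epsilon\,\vartheta(\gamma)|=2|\operatorname{Re}(\sqrt\epsilon\,z(\gamma))|$ and $|a|<\frac12$. So this sum is nonzero when $\gamma$ is loxodromic, which proves (b). ∎

## 3. The hyperbolic pieces

Call a closed oriented irreducible 3-manifold *standard* if its JSJ decomposition is nontrivial and every piece is hyperbolic or is Seifert fibered over an orientable hyperbolic orbifold. Its JSJ tori have types HH, HS and SS, according to the pieces on their two sides. A *$T$-module* means a complex representation of $\pi_1T$.

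In Sections 3 and 4, $M$ is standard, and each hyperbolic piece has at most $b\ge1$ boundary components of type HH.

### 3.1. Matching eigenvalues

Let $M_v$ be a hyperbolic piece. Fill each of its HS tori along $rf$, where $f$ is the adjacent Seifert fiber. For $r$ large, all these curves have length greater than $2\pi$ on the Margulis cusp tori. By the $2\pi$-theorem [BH] and the orbifold theorem [BLP], the result is an admissible hyperbolic orbifold $O_v$. It has at most $b$ cusps, and $\pi_1O_v^\circ=\pi_1M_v$.

**Lemma 3.1.** For an absolute $B$ and all large odd $k$, there are parameters $u$ such that the representations $\eta_v=\eta(u,0)$ have isomorphic restrictions on the two sides of each HH torus. At each cusp the $u_{c,i}$ are distinct.

*Proof.* Let $\alpha,\beta$ be the classes $\alpha_c$ of the two sides of an HH torus $T$. They have area one and induce opposite orientations. Hence $\beta=p\bar\alpha+q\alpha$ with $|p|^2-|q|^2=1$. So $(\alpha,\beta)$ is a basis of $H^1(T;\mathbb C)$ in which $\bar\alpha$, and by symmetry $\bar\beta$, has coordinates of modulus at most one.

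The classes in $2\pi\sqrt{-1}\,H^1(T;\mathbb Z)$ have the form $x\alpha-\bar x\bar\alpha$, where $x$ ranges over a lattice of covolume $\pi^2$. By van der Corput's form of Minkowski's theorem, we can choose $k$ distinct such classes $w_i$, with $w_{-i}=-w_i$ and $|x|=O(\sqrt k)$. Write $w_i=u_i^0\alpha-u_i'^0\beta$.

The odd power sums of $u^0$ and $u'^0$ vanish. So, within the hyperplane of sum zero, the polydiscs of radius 3 about these points lie in $\Omega_B$ for an absolute $B$. We solve, on all HH tori at once,
$$(u_i\alpha+y_i\bar\alpha)-(u_i'\beta+y_i'\bar\beta)=w_i.\tag{9}$$

Let $\delta=Ck^{-1/2}$ be the bound in Theorem 2.1(a). In the bases $(\alpha,\beta)$, the system reads $u=u^0+g(u)$. Here $g$ is continuous, has sum zero at each cusp, and satisfies $\|g\|_\infty\le2\delta$. Brouwer's theorem on the product of the unit polydiscs gives a solution.

By Cauchy's estimate, $dy$ has $\ell^\infty$ operator norm at most $\delta$ on the polydiscs of radius 2. At the solution, therefore,
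$$|y_i-y_{i'}|\le2\delta|u_i-u_{i'}|$$
at each cusp. If $|u_i-u_{i'}|\le1$, this follows by interchanging the two coordinates. Otherwise it follows from $|y|\le\delta$.

Suppose $u_i=u_{i'}$ with $i\ne i'$. Then (9) shows that $(u_i'-u_{i'}')\beta+(y_i'-y_{i'}')\bar\beta$ is nonzero and purely imaginary. Its two coefficients must then have equal nonzero modulus, contradicting the last inequality.

So the $u_i$ are distinct, and likewise the $u_i'$. Both restrictions are thus diagonalizable, and by (9) they have the same characters. ∎

Fix $k$ to be a large odd multiple of $r$, depending only on $b$. Put
$$\Xi_v=(\eta_v\otimes\bar\eta_v\otimes\eta_v^*\otimes\bar\eta_v^*)^{\otimes q},\qquad n_0=\dim\Xi_v=k^{4q}.$$
These representations match across HH tori. They are isomorphic to their complex conjugates and contain a trivial summand.

Call a diagonalizable $T$-module $\Xi$ of dimension $n_0$ *balanced* for $f\in\pi_1T$ if, for every $r$th root of unity $m$, the $m$-eigenspace $\Xi_m$ of $f$ has the following properties:

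- its dimension is $n_0/r$;
- its determinant is the trivial character;
- no character occupies more than $1/100$ of it.

**Lemma 3.2.** For some $q$ depending only on $k$, $\Xi_v$ is balanced for the fiber on each HS torus.

*Proof.* Write $\Xi_v=\eta_v\otimes\Xi'$. Since $r\mid k$, the eigenvalues of $f$ on each factor are equidistributed among the $r$th roots of unity. This gives the dimension. It also gives
$$\det\Xi_m=(\det\eta_v)^{\dim\Xi'/r}(\det\Xi')^{k/r}=1.$$

By Theorem 2.1(b), for some $\gamma$ the numbers $\log|\chi_i(\gamma)|$ are not all equal. Choose $i$ uniformly at random. By the Kolmogorov–Rogozin inequality [Ro], a sum of $q$ independent copies of this variable takes no value with probability greater than $C\sqrt{k/q}$. This bounds the proportion of $\Xi_v$ occupied by any character, so large $q$ suffices. ∎

### 3.2. Inserting unipotent modules

For a line $\sigma\subset H^1(T;\mathbb C)$ spanned by $\psi$, let $J_d(\sigma)$ be the module $\mathbb C[x]/(x^d)$ on which $\gamma$ acts by $\exp(\psi(\gamma)x)$.

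Let $\mathcal O_d=\mathbb C[x_1,x_2]/(x_1,x_2)^d$. A holomorphic germ $\ell:(\mathbb C^2,0)\to(H^1(T;\mathbb C),0)$ makes $\mathcal O_d$ a $T$-module, with $\gamma$ acting by $\exp\ell(\gamma)$. Changing coordinates shows the following.

- If $\ell$ is a local isomorphism, the module does not depend on $\ell$. Call it $P_d$.
- If $\ell$ is a submersion onto $\sigma$, the module is $Q_d(\sigma)=J_d(\sigma)\oplus\dots\oplus J_1(\sigma)$.

For an invertible operator $f$, let $\nu$ be the logarithm of its unipotent part on the generalized $m$-eigenspace. Its *multiplicity spaces* are
$$U_{m,s}=(\ker\nu\cap\operatorname{im}\nu^{s-1})/(\ker\nu\cap\operatorname{im}\nu^s).$$
The dimension of $U_{m,s}$ is the number of Jordan blocks of size $s$ and eigenvalue $m$. The centralizer of $f$ acts on $U_{m,s}$. On an HS torus we always take $f$ to be the fiber.

**Lemma 3.3.** Let $d\in\{2,3\}$ and write $\Xi=\Xi_v$.

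1. There is a representation $V_d$ of $\pi_1M_v$ that restricts to $\Xi\otimes P_d$ on each HH boundary component. On each HS torus it has $U_{m,s}\cong\Xi_m$ for $s\le d$ and $U_{m,s}=0$ for $s>d$.
2. For each HH boundary component $c$ and each line $\sigma$, there is a representation $V_d(c,\sigma)$ with the same description as $V_d^{\oplus k}$, except that at $c$ it restricts to $\Xi\otimes(Q_d(\sigma)\oplus P_d^{\oplus(k-1)})$.

*Proof.* Consider the family $\eta(u,\zeta)\otimes e^\psi$ near $\eta_v$, where $\psi\in H^1(O_v;\mathbb C)$. It is holomorphically diagonalizable on each boundary torus. At a cusp $c$ its characters are $\exp\ell_{c,i}$, where
$$\ell_{c,i}=u_{c,i}\alpha_c+y_{c,i}\bar\alpha_c+\psi|_{T_c}.$$

*Claim.* Let $(c,i)\ne(c',i')$. Let $\lambda,\lambda'$ be linear functionals on $H^1(T_c;\mathbb C)$ and $H^1(T_{c'};\mathbb C)$, with $|\lambda(\bar\alpha_c)|\le|\lambda(\alpha_c)|$. If $\lambda\,d\ell_{c,i}+\lambda'd\ell_{c',i'}=0$, then $\lambda=\lambda'=0$.

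Suppose not, and scale so that the largest of $|\lambda(\alpha_c)|$, $|\lambda'(\alpha_{c'})|$, $|\lambda'(\bar\alpha_{c'})|$ is one. Test the relation on $\partial/\partial u_{c,i}-\partial/\partial u_{c,i''}$, with $i''\ne i,i'$. This gives $\lambda(\alpha_c)=O(\delta)$. Similarly $\lambda'(\alpha_{c'})=O(\delta)$. So $\lambda=O(\delta)$ and $|\lambda'(\bar\alpha_{c'})|=1$.

By Poincaré duality, the image $\mathcal L$ of $H^1(O_v;\mathbb R)$ in $\bigoplus_cH^1(T_c;\mathbb R)$ is Lagrangian. In the Hodge metric its orthogonal complement is $*\mathcal L$. If $x\in H^1(T_{c'};\mathbb R)$ is a unit vector, one of $x$ and $*x$ therefore projects to some $\psi\in\mathcal L$ with $|\psi|^2\ge\frac12$. Then $|\psi_{c'}|\ge\frac12$ and $|\psi_c|\le1$. Since $\psi$ is real, its $\alpha_{c'}$- and $\bar\alpha_{c'}$-coefficients have equal modulus. Testing the relation on $\psi$ gives a contradiction for small $\delta$, proving the claim.

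Taking $\lambda=0$ shows that each $d\ell_{c,i}$ is onto. Pull the family back along a germ from $(\mathbb C^2,0)$ with generic differential, and reduce to $\mathcal O_d$. At each cusp we obtain $\eta_v\otimes P_d$.

On an HS torus we obtain a sum of modules $\chi_{s,i}\otimes\mathcal O_d$. The unipotent part of $f$ acts by $\exp\zeta_{s,i}$, and $\zeta_{s,i}$ has nonzero differential. So each summand has exactly one Jordan block of each size $1,\dots,d$. Its multiplicity spaces are lines, on which the torus acts by $\chi_{s,i}$. Tensoring with $\Xi'$ proves (1).

For (2), write $\sigma=\ker\lambda$. First suppose $|\lambda(\bar\alpha_c)|\le|\lambda(\alpha_c)|$. For each $i$, the differential $\lambda\,d\ell_{c,i}$ is nonzero in the $u$-directions. So $\{\lambda\ell_{c,i}=\text{const}\}$ is a smooth hypersurface on which every $d\zeta_{s,i'}$ is nonzero.

On this hypersurface $\ell_{c,i}$ is a submersion onto a translate of $\sigma$. By the claim, all the other $d\ell_{c',i'}$ remain onto. Repeat the construction with a generic germ into the hypersurface. The only change is that $P_d$ becomes $Q_d(\sigma)$ at the index $(c,i)$. Sum over $i$ and tensor with $\Xi'$.

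If $|\lambda(\bar\alpha_c)|>|\lambda(\alpha_c)|$, take the complex conjugate of $V_d(c,\bar\sigma)$. ∎

Let $\mathrm{Ad}_v$ be the adjoint of the discrete faithful representation of the *unfilled* piece $M_v$. On each boundary component $c$ it restricts to $J_3(\tau_c)$ for a non-real line $\tau_c$. On an HH component, let $\tau_c'$ be the line coming from the other side. If $M_v$ has $b_v$ HH components, put
$$W_v=\Xi_v\oplus(\Xi_v\otimes\mathrm{Ad}_v)\oplus\bigoplus_{c\text{ of type HH}}\big(V_3(c,\tau_c')\oplus V_2(c,\tau_c)\big)\oplus(V_3\oplus V_2)^{\oplus k(b-b_v)}.$$

On an HH torus, $W_v$ restricts to
$$\Xi_v\otimes\Big(\mathbb C^3\oplus J_3(\tau)\oplus J_3(\tau')\oplus J_2(\tau)\oplus J_2(\tau')\oplus(P_3\oplus P_2)^{\oplus(kb-1)}\Big).$$
This is symmetric in the two sides, so **the $W_v$ match across all HH tori**. Each $W_v$ has $\mathrm{Ad}_v$ as a summand.

On an HS torus, the Jordan blocks of $f$ have size at most three, and
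$$U_{m,s}\cong\Xi_m^{\oplus e_s},\qquad(e_1,e_2,e_3)=(2kb+1,\ 2kb,\ kb+1),\tag{10}$$
with $\Xi$ balanced.

## 4. The Seifert pieces

**Lemma 4.1.** Let $\Phi$ be an invertible matrix with Jordan blocks of size at most three, and let $g_1,\dots,g_p$ lie in its centralizer $Z(\Phi)$. Suppose that for each eigenvalue $m$, the spaces $U_{m,1},U_{m,2},U_{m,3}$ have distinct dimensions, all at least 100. Suppose also that on each such space $U$, every $g_l$ is diagonalizable with determinant one, and
$$\sum_l\Big(1-\frac{m_l}{\dim U}\Big)\ge2.1,\tag{11}$$
where $m_l$ is the largest multiplicity of an eigenvalue of $g_l$ on $U$.

Then some $Z(\Phi)$-conjugates of $g_1,\dots,g_p$ have product one.

*Proof.* We may assume that $\Phi$ has one eigenvalue, and we drop it from the notation.

*Step 1: an irreducible solution on each $U_s$.* Let $n=\dim U_s$, and order the eigenvalue multiplicities of $g_l$ as $m_{l1}\ge m_{l2}\ge\cdots$. Form a star-shaped graph with a vector $\alpha$ that takes the value $n$ at the centre $0$, and the nonzero values $n-m_{l1}-\dots-m_{lj}$ along the $l$th leg. Let $(\,,)$ be the Cartan form and put $\mathsf p(\beta)=1-\frac12(\beta,\beta)$.

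Crawley-Boevey and Shaw [CS, Theorem 1.1] prove the following. If the product of the determinants is one, $\alpha$ is a positive root, and $\mathsf p(\alpha)>\sum\mathsf p(\beta_a)$ for every decomposition of $\alpha$ into $t\ge2$ positive roots $\beta_a$, then there are matrices in the given classes with product one and no common proper invariant subspace.

Write $\varepsilon_x$ for the coordinate vectors. Our ordering gives $(\alpha,\varepsilon_x)\le0$ on the legs, and (11) gives $(\alpha,\varepsilon_0)\le-n/10$. So $\alpha$ lies in the fundamental region and is a root. For $0\le\beta\le\alpha$ with $\beta\ne0,\alpha$,
$$-(\beta,\alpha-\beta)=\sum_{\text{edges }xy}\alpha_x\alpha_y\Big(\frac{\beta_x}{\alpha_x}-\frac{\beta_y}{\alpha_y}\Big)^2-\sum_x(\alpha,\varepsilon_x)\,\beta_x\Big(1-\frac{\beta_x}{\alpha_x}\Big).$$
If $0<\beta_0<n$, this is at least $(n-1)/10\ge2$. Otherwise one of $\beta$ and $\alpha-\beta$, say $\gamma$, is supported on the legs, and the left side is $(\gamma,\gamma)-(\gamma,\alpha)\ge2$. Hence
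$$\mathsf p(\alpha)-\sum_a\mathsf p(\beta_a)=1-t-\tfrac12\sum_a(\beta_a,\alpha-\beta_a)\ge1 .$$
The theorem applies. We obtain irreducible local systems $U_1,U_2,U_3$ on the $p$-holed sphere $\Sigma$. They are pairwise non-isomorphic, since their dimensions differ.

*Step 2: lifting to $Z(\Phi)$.* Write the space as $\bigoplus_s U_s\otimes\mathbb C[\nu]/(\nu^s)$. The commutant of $\Phi$ is a graded algebra $\mathcal A_0\oplus\dots\oplus\mathcal A_4$. It contains one copy of $\operatorname{Hom}(U_s,U_{s'})$ in each degree $|s-s'|+2a$ with $0\le a<\min(s,s')$. Step 1 solves the equation in degree zero.

We correct the conjugating matrices one degree at a time. The linearized equation in degree $d$ is the map
$$\mathcal A_d^{\,p}\to\mathcal A_d,\qquad(z_l)\mapsto\sum_l\operatorname{Ad}(g_1\cdots g_{l-1})(1-\operatorname{Ad}g_l)z_l,$$
where the $g_l$ act through the solution of Step 1. Its kernel is the space of 1-cocycles of $(\Sigma,\partial\Sigma)$. Its cokernel is $H^2(\Sigma,\partial\Sigma;\mathcal A_d)$, the space of coinvariants.

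By Schur's lemma there are only three scalar obstructions. They are the traces on $\operatorname{End}U_2$ and $\operatorname{End}U_3$ in degree 2, and the trace on $\operatorname{End}U_3$ in degree 4.

A solution through degree one has a class $a\in H^1(\Sigma;\mathcal A_1)$. For $s=2,3$ put $L_s=\operatorname{Hom}(U_s,U_{s-1})$. The image of $H^1(\Sigma,\partial\Sigma;L_s)$ in $H^1(\Sigma;L_s)$ has dimension
$$(p-2)\dim L_s-\sum_l\dim L_s^{g_l}\ \ge\ \tfrac1{10}\dim L_s,$$
by (11). So we can choose the degree-one solution so that both components $a_s\in H^1(\Sigma;L_s)$ are nonzero.

Let $d=2$ or $4$. Alter the solution in degree $d-1$ by a cocycle $z$ with values in $\operatorname{Hom}(U_{s-1},U_s)=L_s^*$. Up to sign, this changes the degree-$d$ obstruction by the cup-product bracket $[a\cup z]$. There is no term quadratic in $z$, since two maps from $U_{s-1}$ to $U_s$ have product zero.

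The trace on $\operatorname{End}U_s$ thus changes by the pairing of $a_s$ with $z$. By Poincaré duality this change can be any complex number. The only other trace that can change is the one on $\operatorname{End}U_{s-1}$.

In degree 2, use first $s=3$ and then $s=2$. In degree 4, use $s=3$. This removes all three obstructions. ∎

The cup products in Step 2 play the role of the Heisenberg summand in [Wi].

**Proposition 4.2.** There is a representation of $\pi_1M$, of dimension depending only on $b$, whose restriction to each piece has a summand $\mathrm{Ad}_v$. For a Seifert piece, $\mathrm{Ad}_v$ is the adjoint of the holonomy of a hyperbolic structure on the base, with cusps or geodesic boundary.

*Proof.* Section 3 assigns a module to each HH and HS torus. Let $T$ be an SS torus, with fibers $f,f'$ and their annihilators $\tau,\tau'\subset H^1(T;\mathbb C)$.

Let $\Xi$ be the sum of $n_0/r^2$ copies of the regular representation of $H_1(T;\mathbb Z/r)$. It is balanced for both fibers, because they are primitive and $r\ge100$ is odd. Choose a line $\sigma\ne\tau,\tau'$ and form
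$$\Xi\otimes\bigoplus_{s=1}^3J_s(\sigma)^{\oplus e_s}.$$
In the part with trivial character, replace one summand $J_3(\sigma)\oplus\mathbb C^3$ by $J_3(\tau)\oplus J_3(\tau')$. Assign the result to $T$.

Now fix a Seifert piece $M_v$, with fiber $f$. Each of its boundary modules has a three-dimensional summand on which $f$ acts trivially, chosen as follows.

- On an SS torus, take $J_3(\tau)$, where $\tau(f)=0$.
- On an HS torus, take $\lambda\oplus1\oplus\lambda^{-1}$ inside the summand $\Xi$, where $\lambda=|\chi_i/\chi_{i'}|^2\ne1$. Such a $\lambda$ exists by Theorem 2.1(b).

The base orbifold has a hyperbolic structure with any prescribed nonnegative boundary lengths. So there is an $\mathrm{Ad}_v$ with exactly these boundary restrictions.

It remains to realize the complementary summands. Their multiplicity spaces are given by (10), except that three characters with trivial product have been removed from $U_{1,1}$. So $f$ acts on all of them by the same matrix $\Phi$, up to conjugacy, and the dimension hypothesis of Lemma 4.1 holds. On each multiplicity space $U$, the torus acts diagonalizably with trivial determinant, and each character has multiplicity at most $\dim U/50$.

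Use the presentation
$$\pi_1M_v=\Big\langle a_i,b_i,x_j,c_l,f\ \Big|\ f\text{ central},\ x_j^{p_j}=f^{q_j},\ \prod[a_i,b_i]\prod x_j\prod c_l=1\Big\rangle .$$
We choose elements of $Z(\Phi)$ as follows.

- For $c_l$, take its action on the $l$th boundary module. This contributes at least $0.98$ to (11).
- For $x_j$, take $\bar x_j\exp(q_j\nu/p_j)$ with $\bar x_j\in\prod GL(U_{m,s})$ diagonalizable. Distribute its eigenvalues as evenly as possible among the $p_j$th roots of $m^{q_j}$. Then change one of them to make the determinant one, which is possible since $m^{\dim U}=1$. This contributes at least $1-1/p_j-0.02$.
- If the genus is positive, add a pair $a,a^{-1}$, where $a$ has distinct eigenvalues and determinant one on each $U$. This contributes at least $1.98$. Any product of a conjugate of $a$ and a conjugate of $a^{-1}$ is a commutator. Send the remaining handle generators to the identity.

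The base is hyperbolic with nonempty boundary, so (11) holds. The worst case is the disc with cone orders 2 and 3, where the sum is at least $\frac12+\frac23+0.94>2.1$.

Lemma 4.1 gives a representation of $\pi_1M_v$. Conjugating $c_l$ within $Z(\Phi)$ does not change the isomorphism type of its boundary module. Adding $\mathrm{Ad}_v$ gives a representation $W_v$ with the assigned restrictions.

All the $W_v$ now match across all JSJ tori, so they assemble to a representation of $\pi_1M$. Its dimension is $n_0(e_1+2e_2+3e_3)$. ∎

## 5. Faithfulness

The next lemma uses Shalen's leading-coefficient method [Sh], with rank-one shears as in [Wi].

**Lemma 5.1.** Let $M$ be standard. Suppose $\theta:\pi_1M\to GL_n(\mathbb C)$ has a summand $\mathrm{Ad}_v$ on each piece. Then $\pi_1M$ has a faithful representation of dimension at most $n^{2n}$.

*Proof.* In each JSJ torus group choose a nontrivial square that is not a power of an adjacent fiber. The edge groups are abelian, so this gives an equivariant family of elements $a_e$, indexed by the edges of the Bass–Serre tree.

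If distinct edges $e,e'$ meet at $v$, then $\mathrm{Ad}_v([a_e,a_{e'}])$ is not unipotent. At a Seifert vertex, $a_e$ and $a_{e'}$ belong to distinct boundary geodesics or cusps of a Fuchsian group, so their commutator has trace greater than 2 in $SL_2(\mathbb R)$. At a hyperbolic vertex, they are squares of parabolics with distinct fixed points in a discrete group. Shimizu's lemma then gives $|\operatorname{tr}[a_e,a_{e'}]-2|\ge16$. In both cases the trace is not $\pm2$.

Consider the polynomial
$$\Psi(A,A')=\det(\lambda AA'-A'A)-(\lambda-1)^n\det(AA').$$
It vanishes when $A=A'$. For $\lambda$ outside a countable set, it is nonzero at $(\theta(a_e),\theta(a_{e'}))$ for all distinct adjacent edges.

The polynomial $\Psi$ is conjugation invariant and has bidegree $(n,n)$. So $\Psi(A,A')=\langle A^{\otimes n},A'^{\otimes n}\rangle$ for an invariant bilinear form on $\mathrm{Sym}^n(\operatorname{End}\mathbb C^n)$. Let $\hat\theta$ be the action of $\pi_1M$ on this space, and put
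$$v_e=\theta(a_e)^{\otimes n},\qquad N_e=v_e\langle v_e,\cdot\rangle .$$
The $N_e$ are equivariant and have square zero. Their product along any reduced edge path is nonzero.

Orient the edges equivariantly and fix a vertex $o$. If $e_1,\dots,e_m$ is the geodesic from $o$ to $go$, define
$$\theta_t(g)=(1\pm tN_{e_1})\cdots(1\pm tN_{e_m})\,\hat\theta(g),$$
where the signs record the direction of traversal. Backtracks cancel, so $\theta_t$ is a homomorphism. The matrix $\theta_t(g)$ has degree exactly $m$ in $t$.

For $t$ outside a countable set, the kernel of $\theta_t$ therefore fixes $o$. Being normal, it fixes the whole orbit of $o$. The action is 2-acylindrical [WZ, Lemma 2.4], so the kernel is trivial. ∎

**Lemma 5.2.** The fundamental groups of closed geometric 3-manifolds embed in a single $GL_n(\mathbb C)$.

*Proof.* Seven of the eight geometries have linear isometry groups, so it remains to treat $\widetilde{SL}_2$. Induction from a subgroup of index $m$ multiplies the dimension by $m$. We may therefore assume that the group is a central extension of a cocompact Fuchsian group $\Gamma$, with nonzero Euler class in $H^2(\Gamma;\mathbb C)=\mathbb C$.

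Let the base have Euler characteristic $\chi$ and $q$ cone points. Since $|\chi|\ge1/42$, we have $q\le2|\chi|+4\le170|\chi|$. On $W=\mathrm{Sym}^{170}\mathbb C^2$, a rotation of order $p$ fixes a subspace of dimension at most $171/p+1$. Hence
$$\dim H^1(\Gamma;W)\ge171|\chi|-q>0 .$$
By Poincaré duality, the Euler class is the cup product of a class in $H^1(\Gamma;W^*)$ and one in $H^1(\Gamma;W)$. These define a block triangular representation of the extension on $\mathbb C\oplus W\oplus\mathbb C$ in which the fiber is a nontrivial transvection. It is faithful. ∎

**Proof of Theorem B.** The solid torus is trivial to handle. In all other cases, attach a copy of (one-holed torus)$\,\times S^1$ to each boundary torus. This embeds $\pi_1M$ in the group of a closed irreducible manifold with the same $b(M)$.

If that manifold is geometric, apply Lemma 5.2. Otherwise it has a standard cover of degree at most four [GHL, §3.3]. In this cover each hyperbolic piece has at most $4b(M)$ HH boundary components. Apply Proposition 4.2 and Lemma 5.1, and induce. ∎

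**Proof of Theorem A.** By Scott's core theorem we may assume the manifold is compact. Pass to the orientation cover, cap off the boundary spheres, and double along the remaining boundary. The number of remaining boundary components is at most the first Betti number. So a subgroup of index at most two embeds in the group of a closed orientable manifold whose rank is bounded in terms of $d$.

By Grushko's theorem the prime factors have bounded rank. By Nisnevič's theorem [Weh, Theorem 2.14], any finite free product of countable subgroups of $GL_n(\mathbb C)$ embeds in $GL_{n+1}(\mathbb C)$. By Lemma 5.2 and a cover of degree at most four, it therefore suffices to treat a standard manifold of bounded rank $d'$.

Weidmann's theorem [Wei] says that a minimal 2-acylindrical splitting of a non-cyclic freely indecomposable group of rank $d'$ has at most $1+4(d'-1)$ vertices. The underlying graph has first Betti number at most $d'$. So the number of JSJ tori is bounded in terms of $d$, and Theorem B applies. ∎

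**Proof of Corollary D.** A subgroup of a 3-manifold group is the fundamental group of a cover. So the image of any homomorphism from a $d$-generated group to a 3-manifold group embeds in $GL_n(\mathbb C)$, where $n=n(d)$.

1. A limit group embeds in an ultraproduct of such images, and hence in $GL_n$ over an ultrapower of $\mathbb C$ indexed by $\mathbb N$. That field is isomorphic to $\mathbb C$.
2. Such a group $G$ is residually a subgroup of $GL_n(\mathbb C)$. Choose a very general point on each of the finitely many irreducible components of $\operatorname{Hom}(G,GL_n(\mathbb C))$. The direct sum of these representations is faithful.
3. By the Hilbert basis theorem, any system of group equations in $d$ variables is equivalent in $GL_n(\mathbb C)$ to a finite subsystem. The two systems are then equivalent in every 3-manifold group. ∎

## 6. An absolute bound in finite covers

Give each boundary torus of an oriented cusped hyperbolic manifold $N$ its boundary orientation. A non-real line in $H^1(T;\mathbb C)$ then has a sign, namely that of $\sqrt{-1}\int_T\psi\wedge\bar\psi$. Lines pull back to finite covers.

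**Lemma 6.1.** Choose a line $\sigma_c$ at each cusp of $N$. Suppose that each is rational or non-real, and that the non-real ones all have the same sign. Then some finite cover of $N$ has, for each $d$, a representation restricting to $Q_d(\sigma)\oplus P_d^{\oplus3}$ on every cusp. This property persists in further finite covers.

*Proof.* We first prove the following statement.

(†) *Given a cusp $c$ and a slope $s$ on it, there is a finite cover in which each lift $\tilde c$ of $c$ admits a cohomology class that is nonzero on $\tilde c$, kills all lifts of $s$, and vanishes on all cusps not lying over $c$.*

Fill all the cusps, using a large multiple of $s$ at $c$, to obtain a closed hyperbolic orbifold. Its group is virtually special [Ag]. By Wise's malnormal special quotient theorem [AGM] and the Dehn filling theorem [Os], it has a hyperbolic virtually special quotient in which the core group at $c$ injects and the other core groups have finite image.

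In such a group every infinite cyclic subgroup is a virtual retract [HW]. So on some finite-index normal subgroup there is a homomorphism to $\mathbb Z$ that is nonzero on a power of the core at $c$. This homomorphism and its conjugates prove (†).

Apply (†) to two slopes on every cusp and pass to a common cover. We may then assume that every restriction $H^1(N;\mathbb C)\to H^1(T_c;\mathbb C)$ is onto.

Temporarily replace the rational lines by non-real lines of the common sign. The Hermitian intersection form vanishes on the image $\mathcal L$ of $H^1(N;\mathbb C)$ in $H^1(\partial N;\mathbb C)$, and it is definite on $\bigoplus\sigma_c$. So $\mathcal L$ maps isomorphically to $\bigoplus H^1(T_c;\mathbb C)/\sigma_c$. Let $(\psi_c)$ be a basis of $\mathcal L$ corresponding to these summands.

Since $\mathcal L$ surjects onto $H^1(T_c;\mathbb C)$, for each $c$ there is $\varphi(c)\ne c$ such that $\psi_{\varphi(c)}$ restricts to a generator of $\sigma_c$. Colour the cusps with three colours so that $c$ and $\varphi(c)$ always differ. Then restore the rational lines and give their cusps a fourth colour.

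Apply (†) again to two slopes on every cusp, including the slope killed by $\sigma_c$ when that line is rational. In a common cover, fix a colour and consider the classes that restrict into $\sigma$ on all cusps of that colour.

By (†), these classes surject onto the cohomology of each cusp of any other colour. They also surject onto $\sigma$ at each cusp of the fixed colour. For this, use $\psi_{\varphi(c)}$ in the non-real case and (†) in the rational case.

Let a generic pair $\psi,\psi'$ of these classes act on $\mathcal O_d$ by $\exp(x_1\psi+x_2\psi')$. The restriction is $Q_d(\sigma)$ on cusps of the fixed colour and $P_d$ on all the others. Sum over the four colours. ∎

**Proof of Theorem C.** By the reductions used for Theorem A and the Kurosh subgroup theorem, we may assume that $M$ is standard.

Give each Seifert base a cusped hyperbolic structure. Then $\mathrm{Ad}_v$ restricts to some $J_3(\tau)$ on every boundary torus of every piece. The line $\tau$ is rational for a Seifert piece and non-real for a hyperbolic piece. Let $\tau'$ be the line from the other side.

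On a hyperbolic piece, Lemma 6.1 applies both to the family $(\tau_c)$ and to the family $(\tau'_c)$. The profinite topology of $\pi_1M$ induces the full profinite topology on each piece [WZ, Theorem A]. So, after passing to a finite cover of $M$, we may assume that both conclusions hold on every hyperbolic piece, and that every Seifert base has genus at least two.

Assign to each torus 100 copies of
$$J_3(\tau)\oplus Q_3(\tau')\oplus Q_2(\tau)\oplus(P_3\oplus P_2)^{\oplus3}.$$
This module is symmetric in $\tau$ and $\tau'$. On a hyperbolic piece it is realized by copies of $\mathrm{Ad}_v$ and of the representations from Lemma 6.1.

On a Seifert piece, realize the displayed copies of $J_3(\tau)$ by copies of $\mathrm{Ad}_v$. On the remaining summand the fiber is unipotent. Its multiplicity spaces have dimensions $1000$, $700$ and $400$, and the torus acts trivially on them.

Proceed as in Proposition 4.2, using a pair $a,a^{-1}$ for each of two handles. These four elements alone ensure (11). We obtain matching representations whose dimension is an absolute constant, and Lemma 5.1 completes the proof. ∎
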